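\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Every non-torus knot group is fully residually alternating]{Every non-torus knot group is\\ fully residually alternating}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ito, Motegi and Teragaito proved that groups of non-trivial knots are fully residually perfect. For hyperbolic knots, Long and Reid had shown that the quotients can be taken finite and simple. We prove that for any non-trivial knot other than a torus knot, each finite subset of the knot group injects under an epimorphism onto the alternating group of degree $n$, for every sufficiently large $n$. The same holds for non-geometric irreducible $3$--manifolds, which answers a question of Aschenbrenner, Friedl and Wilton. It also holds for non-elementary virtually special hyperbolic groups without non-trivial finite normal subgroups, which answers a question of Caprace.
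\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{introduction}

Let $\mathcal P$ be a class of groups. A group $G$ is \emph{residually} $\mathcal P$ when each of its non-trivial elements survives in some quotient belonging to $\mathcal P$. It is \emph{fully residually} $\mathcal P$ when each of its finite subsets injects into such a quotient. An equivalent requirement is that any finitely many non-trivial elements survive in one such quotient.

For a knot $K\subset S^3$ we write $E(K)$ for the exterior, $G(K)$ for the knot group and $K(r)$ for the result of $r$--Dehn filling. Hempel \cite{Hem87} proved that $G(K)$ is residually finite. Our starting point is the following theorem of Ito, Motegi and Teragaito.

\begin{theorem}[{\cite[Theorem~1.4]{IMT}}]
\label{IMT}
For a non-trivial knot $K$, each finite subset of $G(K)$ injects into $\pi_1(K(1/m))$ for all sufficiently large $m$. In particular, $G(K)$ is fully residually perfect.
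\end{theorem}

They present perfect quotients as a weakening of simple ones. Long and Reid \cite{LR} proved that hyperbolic $3$--manifold groups are fully residually finite simple, by reducing the holonomy representation modulo primes. Aschenbrenner, Friedl and Wilton \cite[Question~7.3.4]{AFW} ask whether the groups of non-geometric irreducible $3$--manifolds, such as satellite knot exteriors, are residually finite simple.

We answer this question in a strong form. Let us say that a group $G$ has \emph{Property $(\Alt)$} if for every finite subset $F\subset G$ there is a constant $n_F$ such that, for \emph{every} $n\ge n_F$, some epimorphism from $G$ to the alternating group $\Alt(n)$ is injective on $F$.

\begin{theorem}
\label{knots}
For a non-trivial knot $K$, the following are equivalent.
\begin{enumerate}
\item $G(K)$ has Property $(\Alt)$.
\item $G(K)$ is fully residually finite simple.
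\item $K$ is not a torus knot.
\end{enumerate}
\end{theorem}

For torus knots the center is the only obstruction.

\begin{corollary}
\label{all_knots}
For every non-trivial knot $K$, the quotient of $G(K)$ by its center has Property $(\Alt)$. In particular, $G(K)$ maps onto all but finitely many alternating groups.
\end{corollary}

The alternating quotients can be chosen to factor through the perfect quotients of Theorem~\ref{IMT}.

\begin{theorem}
\label{fillings}
Let $K$ be a non-trivial knot which is not a torus knot, and let $F\subset G(K)$ be finite. For each sufficiently large $m$ there is a constant $n_{F,m}$ such that, for every $n\ge n_{F,m}$, there is an epimorphism $\pi_1(K(1/m))\to\Alt(n)$ for which the composition
\[
G(K)\to\pi_1(K(1/m))\to\Alt(n)
\]
is injective on $F$.
\end{theorem}

These results come from a classification for $3$--manifolds.

\begin{theorem}
\label{manifolds}
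Let $M$ be a compact, connected, orientable $3$--manifold with empty or toroidal boundary and infinite fundamental group. The following are equivalent.
\begin{enumerate}
\item $\pi_1(M)$ has Property $(\Alt)$.
\item $\pi_1(M)$ is residually non-abelian finite simple.
\item $\pi_1(M)$ has no non-trivial abelian normal subgroup.
\end{enumerate}
These conditions hold if $M$ is irreducible and is neither Seifert fibered nor a Sol manifold.
\end{theorem}

Theorem~\ref{manifolds} rests in turn on a theorem about word-hyperbolic groups. We call a group \emph{virtually special} if some subgroup of finite index is the fundamental group of a compact, non-positively curved, special cube complex \cite{HW}.

\begin{theorem}
\label{hyperbolic}
Let $G$ be a non-elementary, virtually special hyperbolic group with no non-trivial finite normal subgroup. Let $J$ be a quasiconvex subgroup of infinite index, $F\subset G-J$ a finite subset, and $\chi\colon G\to\{\pm1\}$ a homomorphism. Then for every sufficiently large $n$ there is a homomorphism $\varphi\colon G\to\Sym(n)$ such that
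\begin{enumerate}
\item $\varphi(G)\supset\Alt(n)$ and $\mathrm{sgn}\circ\varphi=\chi$;
\item some point is fixed by $\varphi(J)$ and is moved by every element of $\varphi(F)$.
\end{enumerate}
\end{theorem}

Take $J$ and $\chi$ trivial. We obtain a positive answer to a problem of Caprace \cite[Problem~5.19(i)]{Cap}, who asks whether these groups are fully residually finite simple, or even fully residually alternating.

\begin{corollary}
\label{Caprace}
Every non-elementary, virtually special hyperbolic group with no non-trivial finite normal subgroup has Property $(\Alt)$.
\end{corollary}

\begin{remark}
Special groups are torsion-free, so virtual specialness persists when we divide by the maximal finite normal subgroup. Hence \emph{every} non-elementary, virtually special hyperbolic group maps onto all but finitely many alternating groups. This includes the amalgams $G_1*_CG_2$ of finite groups with $[G_1:C]\ge2$ and $[G_2:C]\ge3$. Compare the conjecture of D\v{z}ambi\'c and Jones \cite{DJ} discussed after \cite[Problem~5.19]{Cap}.
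\end{remark}

Let us recall the closest earlier results. Free groups are residually alternating by Katz and Magnus \cite{KaM}; for free products see Tamburini--Wilson \cite{TW} and the recent paper of Zhao--Zhang \cite{ZZ}. Wilton \cite{Wil} separated finitely generated subgroups of infinite index in non-abelian free groups by alternating quotients. Buran \cite{Bur} extended this to surface groups, and to convex-cocompact subgroups of suitable right-angled Coxeter and Artin groups. Both of them construct actions of prime degree, for which primitivity is automatic. Alternating quotients of all large degrees were obtained for Fuchsian groups by Everitt \cite{Ev}, confirming a conjecture of Higman.

Our proof borrows two ideas from this literature. One is to join permutation actions along a common pattern, as in the composition of coset diagrams of Higman and Conder \cite{Con,Ev}. The other is to insert a long repetitive part and then apply a theorem of Jordan, as in \cite{Wil,Bur}. Here no explicit presentation is available, and the pattern is a finitely supported cocycle (Section~\ref{regluing}). The main step is to show that regluing an infinite action with virtually abelian image at finitely many places makes it primitive. Finite approximations then give alternating quotients, and a second application of the construction gives all large degrees (Section~\ref{criterion}). The required actions of hyperbolic groups are built in Sections~\ref{combination} and~\ref{construction}.

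\section{Cutting and regluing permutation actions}
\label{regluing}

In this section and the next, $G$ is a group with a fixed finite presentation on a generating set $S$. All $G$--sets carry right actions. The \emph{Schreier graph} of a $G$--set $X$ has vertex set $X$ and an edge $(x,s)$ from $x$ to $xs$ for each $x\in X$ and $s\in S$. Paths may traverse edges in either direction, so a word in $S^{\pm1}$ spells a unique path from each vertex. The \emph{sign character} of a finite $G$--set sends $g\in G$ to the sign of the permutation it induces.

\subsection{Walls}

A \emph{cocycle} on a $G$--set $Y$ is a map $c\colon Y\times G\to\Z$ satisfying
\[
c(y,gh)=c(y,g)+c(yg,h).
\]
Thus $c(y,g)$ is the signed sum of the values of $c$ on the edges of any path from $y$ that spells $g$, and $c(y,\cdot)$ is a homomorphism on the stabilizer of $y$. We say that $c$ is \emph{finitely supported} if it vanishes on all but finitely many edges. In that case an equivariant map $\iota\colon Y\to X$ gives a finitely supported cocycle on $X$, namely
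\[
(\iota_*c)(x,g)=\sum_{\iota(y)=x}c(y,g).
\]

\begin{definition}
Let $H$ be a finitely generated subgroup of $G$. Put $Y=H\backslash G$ and let $y_0\in Y$ be the coset $H$. A \emph{wall} $(H,c,t)$ consists of $H$, a finitely supported cocycle $c$ on $Y$, and an element $t\in H$, such that $c(y_0,t)=1$ and the Schreier graph of $Y$ stays connected when the edges with $c\ne0$ are deleted. These edges are called \emph{wall edges}.
\end{definition}

\begin{lemma}
\label{normalize}
Suppose that $H$ is finitely generated and that $H\backslash G$ carries a finitely supported cocycle $c$ with $c(y_0,H)\neq0$. Then there is a wall with subgroup $H$.
\end{lemma}

\begin{proof}
Deleting the edges with $c\ne0$ leaves finitely many components. Collapse each of these components in the Schreier graph to a point, and choose a spanning tree of the resulting finite graph. There is a function $f\colon Y\to\Z$, constant on each component, such that $c(y,s)=f(ys)-f(y)$ on the edges of this tree. The cocycle $c'(y,g)=c(y,g)-f(yg)+f(y)$ is finitely supported and agrees with $c$ on $\{y_0\}\times H$. The edges on which it vanishes form a connected spanning subgraph. Every other edge can be completed through this subgraph to a loop at $y_0$. Hence all values of $c'$ lie in $c(y_0,H)=e\Z$, where $e\neq0$. The cocycle $c'/e$ gives a wall.
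\end{proof}

Given a wall, we fix once and for all a finite set $B\subset Y$ containing the vertices of the following paths:
\begin{itemize}
\item[(B1)] for each endpoint $y$ of a wall edge, one path from $y_0$ to $y$ without wall edges;
\item[(B2)] for each such $y$, the loops at $y$ spelled by the cyclic permutations of the defining relators;
\item[(B3)] loops at $y_0$ spelling a finite generating set of $H$ which includes $t$.
\end{itemize}

If a point $\omega$ of a $G$--set $\Omega$ is fixed by $H$, we put $\omega[y]=\omega g$ for $y=y_0g\in Y$. This defines an equivariant map $Y\to\Omega$.

\begin{definition}
A set $\Sigma\subset\Omega$ of $H$--fixed points is a \emph{system of sites} if the map $\Sigma\times B\to\Omega$, $(\omega,y)\mapsto\omega[y]$, is injective. A point $\omega$ is a \emph{site} if $\{\omega\}$ is a system of sites.
\end{definition}

\begin{remark}
\label{lift}
Let $\Omega'\to\Omega$ be equivariant. Then the $H$--fixed points of $\Omega'$ lying over a system of sites again form a system of sites. Indeed, an equality $\omega[y]=\omega'[y']$ with $y,y'\in B$ gives $y=y'$ after projection, and then $\omega=\omega'$.
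\end{remark}

\subsection{The reglued action}

Let $\Sigma\subset\Omega$ be a finite system of sites and $\sigma$ a permutation of $\Sigma$. The \emph{cut edges} of $\Omega$ are the edges $(\omega[y],s)$, where $\omega\in\Sigma$ and $(y,s)$ is a wall edge. For these we put
\begin{equation}
\label{twist}
\omega[y]*s=(\sigma^{c(y,s)}\omega)[ys].
\end{equation}
For every other edge $(z,s)$ we put $z*s=zs$.

\begin{lemma}
\label{reglue}
The rule $*$ extends to an action of $G$ on $\Omega$, the \emph{reglued action}, with the following properties.
\begin{enumerate}
\item $\omega*t=\sigma\omega$ for all $\omega\in\Sigma$.
\item If $\Omega$ is finite and $\sigma$ is even, the two actions have the same sign character.
\item Each orbit of the original action stays connected when the cut edges are deleted. If $\Sigma$ meets every orbit and $\sigma$ is transitive on $\Sigma$, the reglued action is transitive.
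\item If an equivalence relation is invariant under the reglued action and $\Sigma$ lies in one class, then the relation is invariant under the original action.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $z\mapsto z*s$ first permutes each of the disjoint sets $\{\omega[y]\mid\omega\in\Sigma\}$, $y\in B$, by a power of $\sigma$, and then applies $s$. So it is a bijection, and if $\Omega$ is finite and $\sigma$ is even, it has the same sign as $s$. We obtain an action of the free group on $S$.

Since $\Sigma$ is a system of sites, \eqref{twist} holds for all $y\in B$ and $s\in S$. Consequently
\begin{equation}
\label{word}
\omega[y]*w=(\sigma^{c(y,w)}\omega)[yw]
\end{equation}
whenever the path spelled by the word $w$ from $y$ has all its vertices in $B$.

Let $r$ be a defining relator and $z\in\Omega$. If the loop spelled by $r$ at $z$ in the original graph has no cut edge, then $z*r=z$. Otherwise write $r=r_1r_2$, where $r_1$ is the part before the first cut edge. Then $z*r_1=\omega[y]$ for some $\omega\in\Sigma$ and some endpoint $y$ of a wall edge. By (B2) and \eqref{word}, the word $r_2r_1$ fixes this point. Thus $z*rr_1=z*r_1$, and $z*r=z$. Hence $*$ is an action of $G$. Assertion (1) follows from (B3) and \eqref{word}, and (2) was shown above.

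(3) The images of the paths in (B1) contain no cut edges, and they join the two endpoints of each cut edge to the same site. This proves the first statement. The second follows from it and (1).

(4) By (B1) and \eqref{word}, we have $\omega[y]\sim\omega'[y]$ for all $\omega,\omega'\in\Sigma$ and every endpoint $y$ of a wall edge. Hence $z*s\sim zs$ for all $z$ and $s$. The quotient map $\Omega\to\Omega/{\sim}$ is therefore equivariant for the original action on $\Omega$ as well.
\end{proof}

\section{Condition for having alternating quotients of all large degrees}
\label{criterion}

We keep a wall $(H,c,t)$ fixed.

\begin{definition}
\label{periodic}
Let $P$ be a finite transitive $G$--set. Suppose that $G$ acts on $Z=P\times\Z$ so that each $g\in G$ takes the \emph{line} $L_p=\{p\}\times\Z$ to $L_{pg}$ by a map of the form $i\mapsto\pm i+k$, where the sign and $k$ depend on $p$ and $g$. We call $Z$ a \emph{periodic $G$--set adapted to the wall} if, for some non-empty system of sites $P_0\subset P$, the following hold.
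\begin{itemize}
\item[(P1)] For each $p$, some element of $G$ acts on $L_p$ by $i\mapsto i+1$.
\item[(P2)] For $p\ne p'$, some element of $G$ fixes $L_p$ pointwise and acts on $L_{p'}$ by a non-zero translation.
\item[(P3)] $H$ fixes $L_p$ pointwise for every $p\in P_0$.
\item[(P4)] Every invariant equivalence relation on $P$ for which $P_0$ lies in one class has only one class.
\end{itemize}
\end{definition}

Throughout this section $Z$ is such a $G$--set. Reduction modulo $m$ gives a finite $G$--set $Z(m)=P\times\Z/m\Z$.

Call a finite $G$--set \emph{attachable} if each of its orbits contains a site. The empty set and $P$ are attachable, and so is a finite disjoint union of attachable sets.

Fix an attachable set $\Delta$ and put $\Omega=Z\sqcup\Delta$. Let $\Sigma$ consist of $P_0\times\{0,1\}$, one site from each orbit of $\Delta$, and, if needed to make $|\Sigma|$ odd, one point of $P_0\times\{2\}$. By (P3) and Remark~\ref{lift}, $\Sigma$ is a system of sites. Let $\sigma$ be a cycle through all points of $\Sigma$; it is an even permutation. The reglued action $*$ on $\Omega$ is transitive by Lemma~\ref{reglue}(3). Since there are only finitely many cut edges,
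\begin{equation}
\label{almost}
\text{for each $g\in G$, we have $z*g=zg$ for all but finitely many $z\in\Omega$.}
\end{equation}

\subsection{The infinite action}

\begin{lemma}
\label{primitive}
The reglued action on $\Omega$ is primitive.
\end{lemma}

\begin{proof}
Let $\sim$ be an invariant equivalence relation other than equality. By transitivity, all its classes have the same cardinality $b\ge2$.

We first show that $b$ is infinite. Suppose not, and fix $p\in P$. For each $p'\ne p$ choose $g_{p'}$ as in (P2). Let $D$ consist of $\Delta$ and all points $z$ with $z*g_{p'}^k\ne zg_{p'}^k$ for some $p'$ and some $1\le k\le b$. This set is finite, so only finitely many points are equivalent to a point of $D$. If $(p,i)$ is not one of them, then its class lies in $L_p$. Indeed, $(p,i)\sim z\in L_{p'}$ would make $(p,i)$ equivalent to the $b+1$ distinct points $zg_{p'}^k$, $0\le k\le b$.

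Thus for all large $i$ we have $(p,i)\sim(p,j(i))$ with $j(i)\ne i$. As the classes are finite, $|j(i)|\to\infty$. By (P1) and \eqref{almost}, there are $\tau\in G$ and $i_0>0$ such that $(p,i)*\tau=(p,i+1)$ whenever $|i|\ge i_0$. If $i\ge i_0$ and $j(i)\ge i_0$ for some $i$, then $(p,i+k)\sim(p,j(i)+k)$ for all $k\ge0$, and so some class contains an infinite arithmetic progression. Otherwise $j(i)\le-i_0$ for all large $i$. Applying $\tau^{i_0-i}$ then gives $(p,i_0)\sim(p,j(i)-i+i_0)$ for all large $i$, so the class of $(p,i_0)$ is infinite. Both cases are contradictions.

Hence the classes are infinite. There are only finitely many lines, so some point $z_1\in Z$ is equivalent to infinitely many points of its own line. Take $p\in P_0$ and $\omega=(p,0)$. By Lemma~\ref{reglue}(3), some word $w$ spells a path from $z_1$ to $\omega$ without cut edges, so that $z_1*w=z_1w=\omega$. Applying $w$ and using \eqref{almost}, we see that $\omega$ is equivalent to infinitely many points $z\in L_p$. By (P3) and \eqref{almost}, one of them satisfies $z*t=z$. Then
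\[
\sigma\omega=\omega*t\sim z*t=z\sim\omega.
\]
Applying powers of $t$ shows that $\Sigma$ lies in one class. By Lemma~\ref{reglue}(4), the relation is invariant under the original action.

Now $(p,0)\sim(p,1)$ and (P1) show that $L_p$ lies in one class. Hence so does every line, and $\sim$ induces an invariant relation on $P$. By (P4), $Z$ lies in one class. Every class is infinite and therefore meets $Z$. So there is only one class.
\end{proof}

We use the following classical result; see \cite[Theorem~3.3D]{DM}.

\begin{theorem}[Jordan, Wielandt]
\label{JW}
If a primitive permutation group on an infinite set contains a non-trivial element of finite support, then it contains every $3$--cycle.
\end{theorem}

\begin{lemma}
\label{three}
Every $3$--cycle of $\Omega$ is induced by an element of $G$ in the reglued action.
\end{lemma}

\begin{proof}
Let $N$ be the kernel of the original action on $\Omega$. A subgroup of finite index in $G$ fixes $\Delta$ pointwise and translates every line, so $G/N$ is virtually abelian. In a finitely generated virtually abelian group, every subgroup is an intersection of subgroups of finite index. So maximal subgroups of $G/N$ have finite index, and $G/N$ has no primitive action on an infinite set. By Lemma~\ref{primitive}, some element of $N$ acts non-trivially in the reglued action. Its support is finite by \eqref{almost}, and Theorem~\ref{JW} applies.
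\end{proof}

\subsection{Finite approximations}

Put $\Omega(m)=Z(m)\sqcup\Delta$, and let $\theta\colon\Omega\to\Omega(m)$ be the reduction map. For $m\ge3$ it takes $\Sigma$ bijectively to a system of sites, by Remark~\ref{lift}. We reglue $\Omega(m)$ using the same cycle $\sigma$. By Lemma~\ref{reglue}, this gives a transitive action and does not change the sign character. The number of cut edges does not depend on $m$.

\begin{proposition}
\label{finite}
For all sufficiently large $m$, the image of the reglued action on $\Omega(m)$ contains the alternating group of $\Omega(m)$.
\end{proposition}

\begin{proof}
Let $V\subset\Omega$ consist of $\Delta$ and the endpoints of the cut edges. Let $V_r$ be the $r$--neighborhood of $V$ in the original Schreier graph. It is finite, and $\theta(V_r)$ is the $r$--neighborhood of $\theta(V)$. For $m$ large in terms of $r$, the map $\theta$ is injective on $V_{2r}$. Then an edge at $z\in V_{2r}$ is cut exactly when the corresponding edge at $\theta(z)$ is cut, and $\theta(z*s^{\pm1})=\theta(z)*s^{\pm1}$. The new edges have both endpoints in $V$, so a path of length at most $r$ from $V_r$ in the reglued graph stays in $V_{2r}$. Hence
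\begin{equation}
\label{local}
\theta(z*w)=\theta(z)*w\quad\text{for $z\in V_r$ and words $w$ of length at most $r$.}
\end{equation}

Suppose that a word $w$ of length $r$ induces a $3$--cycle in the reglued action on $\Omega$. By \eqref{almost}, it moves only finitely many points of $Z$ in the original action. As it maps lines isometrically to lines, it moves none, and so it also acts trivially on $Z(m)$. A path of length $r$ starting outside $V_r$, or outside $\theta(V_r)$, meets no cut edge. Thus in the reglued actions $w$ fixes $\Omega-V_r$ and $\Omega(m)-\theta(V_r)$ pointwise. By \eqref{local}, for large $m$ the word $w$ induces the corresponding $3$--cycle on $\Omega(m)$.

Choose $z\in\Omega$ and a finite set $\Pi\subset\Omega$ with at least three points which contains $z$ and all $z*s$, $s\in S$. By Lemma~\ref{three} and the above, for large $m$ the set $\Pi$ injects into $\Omega(m)$, the image of $G$ contains all $3$--cycles of $\theta(\Pi)$, and $\theta(z)*s\in\theta(\Pi)$ for all $s\in S$.

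Join two points of $\Omega(m)$ if both are moved by one $3$--cycle in the image of $G$. The components of this graph are permuted by $G$, and the component of $\theta(z)$ is preserved by every $s\in S$. By transitivity the graph is connected. A set of $3$--cycles whose supports connect a finite set generates its alternating group, so we are done.
\end{proof}

\subsection{Prescribing the degree and the sign}

\begin{proposition}
\label{degrees}
Let $\chi\colon G\to\{\pm1\}$ be a homomorphism which is trivial on $H$. Let $p_*\in P$, let $J$ be a finitely generated subgroup fixing $L_{p_*}$ pointwise, and let $F$ be a finite set of elements which move $p_*$. Then the conclusion of Theorem~\ref{hyperbolic} holds for $G$, $J$, $F$ and $\chi$.
\end{proposition}

\begin{proof}
Put $d=|P|$. If $m\equiv1\pmod4$, every map $i\mapsto\pm i+k$ is an even permutation of $\Z/m\Z$, so $Z(m)$ and $P$ have the same sign character. Let $\Delta$ be attachable. Apply Proposition~\ref{finite}, for such $m$, to $\Delta\sqcup P$ and to $\Delta\sqcup P\sqcup P\sqcup P$. The degrees obtained are $|\Delta|+(m+1)d$ and $|\Delta|+(m+3)d$. We conclude:

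\smallskip
$(\ast)$ For every large $n\equiv|\Delta|\pmod{2d}$ there is a reglued action of degree $n$ whose image contains $\Alt(n)$ and whose sign character is that of $\Delta$.
\smallskip

The number of cut edges in $(\ast)$ is bounded independently of $n$. So any fixed finite set of words acts as in the original action on all but a bounded number of points of $Z(m)$. We use this twice. First, take words for the generators of $J$ and the elements of $F$. For large $n$, some point $(p_*,i)$ is then fixed by $J$ and moved by all elements of $F$. Second, take words for the generators of $H$ and words leading from $y_0$ to the points of $B$. Since $P_0\times\Z/m\Z$ is a system of sites in $Z(m)$, we obtain:

\smallskip
$(\ast\ast)$ Given $k$, the action in $(\ast)$ has a system of $k$ sites if $n$ is large enough.
\smallskip

It remains to show that every residue class modulo $2d$ contains the cardinality of an attachable set with sign character $\chi$.

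Consider first the cardinalities of attachable sets with trivial sign character. Their residues are closed under addition, so they form a subgroup $I$ of $\Z/2d\Z$. Let $\ell$ be a prime dividing $2d$, and let $k$ be the largest power of $\ell$ dividing $2d$. Apply $(\ast)$ and $(\ast\ast)$ with $\Delta=\emptyset$ and $n=2dn'$, where $n'$ is large and prime to $\ell$. We get an action with image $\Alt(n)$ which has a system $\Sigma'$ of $k$ sites.

The induced action on $k$--element subsets is transitive. Its sign character is trivial because $\Alt(n)$ is perfect. The subset $\Sigma'$ is a site for this action, because the subsets $\{\omega[y]\mid\omega\in\Sigma'\}$, $y\in B$, are disjoint. So the residue of $\binom nk$ lies in $I$. By Lucas' theorem, $\binom nk\equiv n/k\not\equiv0\pmod\ell$. Since $\ell$ was arbitrary, $I=\Z/2d\Z$.

In particular, there is an attachable set $\Delta_1$ of odd cardinality. Let $G$ act on $\Delta_1\times\{\pm1\}$ by $(x,\varepsilon)g=(xg,\varepsilon\chi(g))$. The sign character is $\chi^{|\Delta_1|}=\chi$. Every orbit projects onto an orbit of $\Delta_1$, and $\chi$ is trivial on $H$, so this set is attachable by Remark~\ref{lift}. Its disjoint unions with attachable sets of trivial sign character realize all residues.
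\end{proof}

\section{Combining quasiconvex subgroups}
\label{combination}

In this section $G$ is a non-elementary hyperbolic group with no non-trivial finite normal subgroup. Free products of quasiconvex subgroups with generic elements or generic conjugates are familiar; see \cite{Arz,Cha,AG,HMO}. Lemmas~\ref{generic} and~\ref{attach} are variants of these constructions, and we prove them in the form we need.

Write $|g|$ for word length and $(x\mid y)=\frac12(|x|+|y|-|x^{-1}y|)$. Fix $\delta$ such that
\begin{equation}
\label{delta}
(x\mid z)\ge\min\{(x\mid y),(y\mid z)\}-\delta\qquad(x,y,z\in G).
\end{equation}
Left multiplication extends to the compactification $\overline G=G\cup\partial G$. For $T\subset G$, let $\Lambda T$ be the set of accumulation points of $T$ in $\partial G$. We use the following standard facts \cite{Gro,BH,KS}.
\begin{itemize}
\item $\partial G$ is compact, metrizable and perfect. The kernel of the action on $\partial G$ is finite, and hence trivial here.
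\item The pairs of attracting and repelling fixed points of elements $h$ of infinite order are dense in $\partial G\times\partial G$. The stabilizer of such a pair contains $\langle h\rangle$ with finite index.
\item A subgroup is quasiconvex if and only if it is finitely generated and undistorted. If $J$ is quasiconvex of infinite index, then $\Lambda J$ is nowhere dense.
\end{itemize}

It follows that the fixed set in $\partial G$ of each $g\ne1$ is nowhere dense. Indeed, suppose that $g$ fixes a non-empty open set $U$ pointwise, and choose $h$ of infinite order with both fixed points in $U$. Then $g$ commutes with some $h^k$, $k>0$. The translates of $U$ by powers of $h^k$ cover $\partial G$, so $g=1$.

\subsection{Reduced products}

Given $T\subset G$ and $u\in G$, a \emph{reduced product} is an expression
\[
v=g_0u^{\varepsilon_1}g_1\cdots u^{\varepsilon_k}g_k\qquad(k\ge1,\ g_i\in T,\ \varepsilon_i=\pm1)
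\]
in which $g_i\ne1$ whenever $0<i<k$ and $\varepsilon_{i+1}=-\varepsilon_i$.

\begin{lemma}
\label{generic}
Suppose that $1\in T=T^{-1}$ and that $\Lambda T$ is nowhere dense. Let $U_{+1},U_{-1}$ be open subsets of $\overline G$ which meet $\partial G$. Then there is $u\in G$ such that every reduced product $v$ satisfies:
\begin{enumerate}
\item $|v|\ge k+\sum_i|g_i|$; in particular $v\neq1$;
\item if $g_0=1$, then $v\in U_{\varepsilon_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Baire's theorem we can choose $\xi_{\pm1}\in(U_{\pm1}\cap\partial G)-\Lambda T$ with trivial stabilizers and in distinct $G$--orbits. Taking high powers of suitable elements of infinite order, we find $u_n\in G$ with $u_n^\varepsilon\to\xi_\varepsilon$ for $\varepsilon=\pm1$. We claim that there is a constant $C$ such that, for all large $n$, all $g\in T$ and all signs $\varepsilon,\varepsilon'$,
\begin{align}
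(u_n^\varepsilon\mid g)&\le C,\label{a}\\
(u_n^\varepsilon\mid gu_n^{\varepsilon'})&\le C\quad\text{unless $g=1$ and $\varepsilon=\varepsilon'$.}\label{b}
\end{align}
If no constant worked in \eqref{a}, a sequence in $T$ would converge to some $\xi_\varepsilon$. If no constant worked in \eqref{b}, then along a subsequence $g_nu_n^{\varepsilon'}\to\xi_\varepsilon$, where $g_n\in T$ and $(g_n,\varepsilon')\ne(1,\varepsilon)$. We may assume that $g_n$ is a constant $g$ or that $|g_n|\to\infty$. In the first case $g\xi_{\varepsilon'}=\xi_\varepsilon$, contrary to our choice. In the second case
\[
(g_n\mid g_nu_n^{\varepsilon'})=|g_n|-(g_n^{-1}\mid u_n^{\varepsilon'})\to\infty
\]
by \eqref{a}, so $g_n\to\xi_\varepsilon$, which is also impossible. This proves the claim.

Put $C'=C+\delta$ and $u=u_n$, where $n$ is so large that $|u|\ge4C'+1$. We show by induction on $k$ that every reduced product with $g_0=1$ satisfies
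\begin{equation}
\label{start}
(u^{\varepsilon_1}\mid v)\ge|u|-C'.
\end{equation}
For $k=1$ this follows from \eqref{a} and the identity $(x\mid xy)=|x|-(x^{-1}\mid y)$. Assume it for $v$, put $\varepsilon=\varepsilon_1$, and let $g\in T$. By \eqref{delta}, \eqref{a} and \eqref{start}, we have $(g^{-1}\mid v)\le C'$. Hence
\[
(gu^\varepsilon\mid gv)=|g|+(u^\varepsilon\mid v)-(g^{-1}\mid u^\varepsilon)-(g^{-1}\mid v)\ge|u|-3C'>C'.
\]
If $u^\eta gv$ is reduced, then \eqref{delta} and \eqref{b} now give $(u^{-\eta}\mid gv)\le C'$. This is \eqref{start} for $u^\eta gv$.

Recall that $|xy|=|x|+|y|-2(x^{-1}\mid y)$. The bounds just obtained show that, when a reduced product is multiplied out from the right, each of the $2k$ multiplications loses at most $2C'$ in length. Thus $|v|\ge k(|u|-4C')+\sum|g_i|$, which gives (1). Since $u_n^\varepsilon\to\xi_\varepsilon$, inequality \eqref{start} gives (2) once $n$ is large enough.
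\end{proof}

\subsection{Creating sites}

\begin{lemma}
\label{attach}
Let $J$ and $H$ be quasiconvex subgroups of infinite index, with $H$ infinite. Let $\Pi\subset J\backslash G$ and $B\subset H\backslash G$ be finite. Then there are an element $u\in G$ and a quasiconvex subgroup $J'\supset J$ of infinite index with the following property. If $\bar x$ denotes the image of $x\in\Pi$ in $J'\backslash G$, then each $\bar xu$ is fixed by $H$, and the map
\[
\Pi\sqcup(\Pi\times B)\to J'\backslash G,\qquad x\mapsto\bar x,\quad(x,y)\mapsto(\bar xu)[y],
\]
is injective.
\end{lemma}

\begin{proof}
Write $\Pi=\{Ja_1,\dots,Ja_r\}$ and choose one further coset $Ja_{r+1}$. Let $D\subset G$ be a finite set containing $1$, all $a_i$, and representatives of the cosets in $B$. Put $T=D^{-1}(J\cup H)D$. Then $\Lambda T$ is a finite union of translates of $\Lambda J$ and $\Lambda H$, so it is nowhere dense. Take $u$ from Lemma~\ref{generic} and put $H_i=a_iuHu^{-1}a_i^{-1}$.

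An element of the abstract free product $J*H_1*\cdots*H_{r+1}$ whose normal form has $k\ge1$ syllables from the groups $H_i$ maps to
\begin{equation}
\label{normal}
\gamma=(j_0a_{i_1})\,uh_1u^{-1}\,(a_{i_1}^{-1}j_1a_{i_2})\,uh_2u^{-1}\cdots uh_ku^{-1}\,(a_{i_k}^{-1}j_k).
\end{equation}
Here $j_l\in J$, $h_l\in H-\{1\}$, and $j_l\ne1$ if $i_l=i_{l+1}$. Since the cosets $Ja_i$ are distinct, this is a reduced product. By Lemma~\ref{generic}(1) the free product embeds in $G$, and $\sum|j_l|+\sum|h_l|$ is at most a constant multiple of $|\gamma|$. As $J$ and $H$ are undistorted, so is $J'=J*H_1*\cdots*H_r$. It has infinite index because it meets the infinite group $H_{r+1}$ trivially. For $i\le r$, the coset $J'a_iu$ is fixed by $H$.

To prove injectivity, suppose that $v^{-1}\gamma v'=1$ with $\gamma\in J'$. Here $v$ is $a_i$ or $a_iub$, and $v'$ is $a_{i'}$ or $a_{i'}ub'$, where $i,i'\le r$ and $Hb,Hb'\in B$. Choose $\gamma$, and the representatives $b,b'$ within their cosets, so that the number $k$ in \eqref{normal} is minimal; we put $k=0$ if $\gamma\in J$.

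Assume that $k\ge1$. If $v=a_iub$ and $a_i^{-1}j_0a_{i_1}=1$, then $i=i_1$ and $j_0=1$, and replacing $b$ by $h_1^{-1}b$ lowers $k$. The same applies at the right end. So $v^{-1}\gamma v'$ is a reduced product, and cannot be trivial.

Hence $\gamma\in J$. If exactly one of $v,v'$ involves $u$, then $v^{-1}\gamma v'$ is again reduced, which is impossible. If neither does, then $i=i'$. If both do, then $b^{-1}u^{-1}(a_i^{-1}\gamma a_{i'})ub'=1$ forces $a_i^{-1}\gamma a_{i'}=1$, so that $i=i'$ and $b=b'$.
\end{proof}

\subsection{Existence of a wall}

\begin{lemma}
\label{wall}
If $G$ is virtually special and $G_1$ is a subgroup of finite index, then $G$ has a wall $(H,c,t)$ such that $H\subset G_1$ and $H$ is quasiconvex of infinite index.
\end{lemma}

\begin{proof}
A subgroup $G_0$ of finite index acts freely and cocompactly on a locally finite CAT(0) cube complex $\mathcal X$. Choose a $G_0$--equivariant quasi-isometry $q$ from $G$ to $\mathcal X$ with values in the vertex set. It identifies $\partial G$ with $\partial\mathcal X$.

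An axis of a non-trivial element of $G_0$ passes from one side of some hyperplane $\mathcal H$ to the other. The distance to $\mathcal H$ is a convex function along the axis, so it tends to infinity in both directions. Hence neither endpoint of the axis is a limit point of $\mathcal H$. Let $W\subset G_0$ be the stabilizer of one of the two half-spaces, and let $A\subset G$ be the preimage of this half-space under $q$. The group $W$ acts cocompactly on the convex set $\mathcal H$, so it is quasiconvex. It has infinite index, since $\Lambda W\neq\partial G$.

Every geodesic between the two half-spaces meets $\mathcal H$, so a common limit point of the half-spaces is a limit point of $\mathcal H$. Therefore the two endpoints of the axis have open neighborhoods $U_{\pm1}$ in $\overline G$ with
\[
U_{+1}\cap G\subset A,\qquad U_{-1}\cap A=\emptyset.
\]
We have $WA=A$, and the edges of the Cayley graph between $A$ and $G-A$ lie within a bounded distance of $W$. So $c_0(Wg,h)=\mathbf 1_A(gh)-\mathbf 1_A(g)$ is a finitely supported cocycle on $W\backslash G$.

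Take $u$ from Lemma~\ref{generic} for $T=W$ and these neighborhoods. Then $\langle W,u\rangle=W*\langle u\rangle$, and $H'=W*\langle u^2\rangle$ is undistorted. It has infinite index in $G$: it is cyclic if $W=\{1\}$, and otherwise it is a proper free factor of the subgroup $H'*uWu^{-1}$. Push $c_0$ forward to a cocycle $c'$ on $H'\backslash G$. Then
\[
c'(H',u^2)=\sum_{Wh\in W\backslash H'}\bigl(\mathbf 1_A(hu^2)-\mathbf 1_A(h)\bigr).
\]
Each coset $Wh\ne W$ is represented by a unique reduced product with $g_0=1$. By Lemma~\ref{generic}(2), the coset lies in $A$ exactly when $\varepsilon_1=+1$. The cosets $Wh$ and $Whu^2$ have the same $\varepsilon_1$ unless one of them is $W$. So only $h=1$ and $h=u^{-2}$ contribute, and
\[
c'(H',u^2)=(1-\mathbf 1_A(1))+(\mathbf 1_A(1)-0)=1.
\]
Put $H=H'\cap G_1$, and pull $c'$ back along the finite-to-one map $H\backslash G\to H'\backslash G$. The result is finitely supported, and at the base point it is non-zero on a power of $u^2$ lying in $H$. Lemma~\ref{normalize} completes the proof.
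\end{proof}

\section{Construction of a periodic action}
\label{construction}

A subgroup is \emph{separable} if it is an intersection of subgroups of finite index. We need the following theorem of Haglund and Wise. They state it for special groups, and the conclusion passes to overgroups of finite index.

\begin{theorem}[{\cite[Theorem~1.3]{HW}}]
\label{separable}
Quasiconvex subgroups of virtually special hyperbolic groups are separable.
\end{theorem}

\begin{proposition}
\label{existence}
Let $G$, $J$ and $F$ be as in Theorem~\ref{hyperbolic}, and let $(H,c,t)$ be a wall with $H$ quasiconvex of infinite index. Then there are a periodic $G$--set $P\times\Z$ adapted to the wall and a point $p_*\in P$ such that $J$ fixes $L_{p_*}$ pointwise and every element of $F$ moves $p_*$.
\end{proposition}

\begin{proof}
We create two families of sites. The first will give (P4), and the second will carry a cocycle which defines the lines.

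Let $x_*\in J\backslash G$ be the coset $J$. Choose a finite set $\Pi_0\subset J\backslash G$ containing $x_*$, $x_*S$, $x_*F$, and the vertices of loops at $x_*$ which spell generators of $J$. The group $H$ is infinite, since it maps onto $\Z$. Apply Lemma~\ref{attach} to $\Pi_0$ and $B$, and then apply it again to the finite set so obtained. Identifying finite sets with their injective images, we get elements $u_1,u_2$, a quasiconvex subgroup $J_2\supset J$, and subsets
\begin{align*}
\Pi_1&=\Pi_0\sqcup\{(xu_1)[y]\mid x\in\Pi_0,\ y\in B\},\\
\Pi_2&=\Pi_1\sqcup\{(xu_2)[y]\mid x\in\Pi_1,\ y\in B\}
\end{align*}
of $J_2\backslash G$ in which all the listed points are distinct. By Theorem~\ref{separable}, there is an equivariant map from $J_2\backslash G$ onto a finite $G$--set $Q$ which is injective on $\Pi_2$. From now on we regard $\Pi_2$ as a subset of $Q$.

For $x\in\Pi_1$ define $\iota_x\colon Y\to Q$ by $\iota_x(y)=(xu_2)[y]$. Choose distinct positive integers $\lambda_x$, and consider the cocycle
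\[
\alpha=\sum_{x\in\Pi_1}\lambda_x\,(\iota_x)_*c
\]
on $Q$. It vanishes on every edge which starts in $\Pi_1$, and $\alpha(\iota_x(y),s)=\lambda_xc(y,s)$ for $y\in B$ and $s\in S$. By (B3) and the choice of $\Pi_0$, we obtain:
\begin{itemize}
\item[(i)] $J$ fixes $x_*$ and $\alpha(x_*,J)=0$. For $x\in\Pi_0$, the group $H$ fixes $xu_1$ and $\alpha(xu_1,H)=0$.
\item[(ii)] The element $w=u_2tu_2^{-1}$ fixes every $x\in\Pi_1$, and $\alpha(x,w)=\lambda_x$.
\end{itemize}

Let $N$ be the kernel of the action on $Q$. For each $x\in Q$, the map $\alpha_x=\alpha(x,\cdot)\colon N\to\Z$ is a homomorphism; let $N_x$ be its kernel. The cocycle identity gives
\begin{equation}
\label{conj}
\alpha_{xg}(\nu)=\alpha_x(g\nu g^{-1})\qquad(g\in G,\ \nu\in N).
\end{equation}
Hence $N_{xg}=g^{-1}N_xg$, and all the $\alpha_x$ have the same image. This image is non-zero by (ii), since a positive power $w^e$ lies in $N$. So $N/N_x\cong\Z$, and $N_x\subset N_{x'}$ implies that $N_x=N_{x'}$ and $\alpha_x=\pm\alpha_{x'}$.

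Let $P=\{N_x\mid x\in Q\}$, with $G$ acting by conjugation. The map $\kappa\colon Q\to P$, $x\mapsto N_x$, is equivariant and onto. It is injective on $\Pi_1$, because the numbers $\alpha_x(w^e)=e\lambda_x$ are positive and distinct. Put $p_*=\kappa(x_*)$. Since $F\cap J=\emptyset$ and $x_*F\subset\Pi_0$, every element of $F$ moves $p_*$.

The stabilizer $G_*$ of $p_*$ is the normalizer of $N_{x_*}$. The group $G_*/N_{x_*}$ contains $N/N_{x_*}\cong\Z$ with finite index, so it maps with finite kernel onto $\Z$ or onto the infinite dihedral group. Thus $G_*$ acts on $\Z$ by maps $i\mapsto\pm i+k$. The unit translation occurs among them, and $N$ acts by translations with kernel $N_{x_*}$.

Let $Z=\Z\times_{G_*}G$ be the induced $G$--set. A choice of coset representatives identifies it with $P\times\Z$, with an action of the form required in Definition~\ref{periodic}, and (P1) holds. The group $N$ acts on $L_{\kappa(x)}$ by translations with kernel $N_x$. Since none of the groups $N_x$ is properly contained in another, (P2) holds.

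Suppose that $h\in G$ fixes $x\in Q$ and that $\alpha(x,h)=0$. Then $h$ preserves $L_{\kappa(x)}$. By \eqref{conj}, its action on this line commutes with the non-zero translations coming from $N$, so it is a translation. A positive power of $h$ lies in $N_x$, so $h$ fixes the line pointwise. In particular, (i) shows that $J$ fixes $L_{p_*}$ pointwise.

Finally, put $P_0=\{\kappa(xu_1)\mid x\in\Pi_0\}$. This is a system of sites, since $\kappa$ is injective on $\Pi_1$. Condition (P3) follows from (i) and the preceding paragraph. Suppose that $P_0$ lies in one class of an invariant equivalence relation on $P$. Applying $u_1^{-1}$, we find that $p_*\sim p_*s$ for all $s\in S$. So the class of $p_*$ is $G$--invariant and equals $P$. This is (P4).
\end{proof}

\section{Proofs of Theorems~\ref{knots}, \ref{fillings}, \ref{manifolds} and \ref{hyperbolic}}
\label{proofs}

\subsection{Proof of Theorem~\ref{hyperbolic}}

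The group $G$ is finitely presented, and $J$ is finitely generated. Lemma~\ref{wall}, applied with $G_1=\ker\chi$, gives a wall whose subgroup lies in $\ker\chi$. Proposition~\ref{existence} gives a periodic $G$--set adapted to this wall, and Proposition~\ref{degrees} gives the conclusion. \qed

\subsection{Proof of Theorem~\ref{manifolds}}

If any finitely many non-trivial elements of a group survive in a quotient with Property $(\Alt)$, then the group itself has Property $(\Alt)$. We combine this observation with the classical passage from a splitting to a splitting with finite vertex groups; compare \cite{Bau,Hem87}.

\begin{lemma}
\label{splitting}
Let $G$ be a non-solvable group which is an amalgam $G_1*_CG_2$ with $G_1\ne C\ne G_2$, or an HNN extension $G_1*_C$. If $C$ is separable in $G$ and contains no non-trivial normal subgroup of $G$, then $G$ has Property $(\Alt)$.
\end{lemma}

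\begin{proof}
Let $F\subset G-\{1\}$ be finite. We may assume that it contains an element of the second derived subgroup. Each $f\in F$ has a conjugate $f'\notin C$. By separability there is a homomorphism $q$ from $G$ onto a finite group such that $q(f')\notin q(C)$ for all $f\in F$. In the amalgam case we may also require that $q(G_1)\ne q(C)\ne q(G_2)$.

In the amalgam case put $\Gamma=q(G_1)*_{q(C)}q(G_2)$. In the HNN case, with stable letter $\tau$, let $\Gamma$ be the HNN extension of $q(G_1)$ along the isomorphism $q(C)\to q(\tau^{-1}C\tau)$ given by conjugation by $q(\tau)$. In both cases $q$ factors through an epimorphism $G\to\Gamma$. The group $\Gamma$ is infinite, finitely generated and virtually free, and it acts minimally on its Bass--Serre tree.

The kernel $\Gamma_0$ of this action lies in the finite edge group $q(C)$. So no $f'$, and hence no $f\in F$, dies in $\Gamma/\Gamma_0$. The fixed set of a finite normal subgroup of $\Gamma$ is a non-empty invariant subtree, so every such subgroup lies in $\Gamma_0$. Thus $\Gamma/\Gamma_0$ is an infinite virtually free group with no non-trivial finite normal subgroup. If it were elementary, it would be infinite cyclic or infinite dihedral, and hence metabelian. This is excluded by the choice of $F$. Finite graphs are special cube complexes, so Corollary~\ref{Caprace} applies to $\Gamma/\Gamma_0$.
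\end{proof}

Now put $G=\pi_1(M)$. The implication $(1)\Rightarrow(2)$ is clear. An abelian normal subgroup dies in every non-abelian simple quotient, which gives $(2)\Rightarrow(3)$.

Assume (3). Then $G$ is not solvable. Also $M$ is not Seifert fibered, since otherwise a regular fiber would generate an infinite cyclic normal subgroup. By the Geometrization Theorem \cite[Section~1.7]{AFW}, one of the following three cases occurs.

\medskip\noindent
\textbf{(a) $M$ is reducible.}
Since $G\not\cong\Z$, the manifold is a non-trivial connected sum, and $G$ is a non-trivial free product by the Poincar\'e conjecture. The group $G$ is residually finite \cite{Hem87,AFW}, so Lemma~\ref{splitting} applies with $C=\{1\}$.

\medskip\noindent
\textbf{(b) $M$ is irreducible and contains an embedded incompressible torus $T$ which is not boundary-parallel.}
Then $G$ is an amalgam or an HNN extension over $C=\pi_1(T)$. In the amalgam case $C$ is a proper subgroup of both factors, for otherwise one side of $T$ would be a product $T\times[0,1]$ \cite[Theorem~10.2]{Hem76}. Abelian subgroups of the fundamental group of a Haken $3$--manifold are separable by Hamilton \cite{Ham}. By (3), $C$ contains no non-trivial normal subgroup of $G$. So Lemma~\ref{splitting} applies.

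\medskip\noindent
\textbf{(c) The interior of $M$ is hyperbolic of finite volume.}
If $M$ is closed, then $G$ is torsion-free and non-elementary hyperbolic. It is virtually special by Agol's theorem \cite{Agol}, together with \cite{KM,BW}. So Corollary~\ref{Caprace} applies. If $\partial M\ne\emptyset$, then by Thurston's hyperbolic Dehn surgery theorem the holonomy of $M$ is an algebraic limit of the holonomies of closed hyperbolic Dehn fillings. Hence any finitely many non-trivial elements of $G$ survive in one such filling; see also \cite[(E.5)]{AFW}. The closed case now applies.

\medskip
This proves $(3)\Rightarrow(1)$. Finally, let $M$ be irreducible and neither Seifert fibered nor a Sol manifold. Then $G$ is torsion-free, and it is not virtually polycyclic \cite[Section~1.11]{AFW}. Minasyan and Osin \cite[Corollary~2.9]{MO} show that a compact orientable irreducible $3$--manifold whose group is not virtually polycyclic is Seifert fibered or has acylindrically hyperbolic group. So $G$ is acylindrically hyperbolic. Its non-trivial normal subgroups are infinite, and hence acylindrically hyperbolic too \cite[Corollary~1.5]{Osin}. In particular they are non-abelian, and (3) holds. \qed

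\subsection{Proofs of Theorem~\ref{knots} and Corollary~\ref{all_knots}}

The implication $(1)\Rightarrow(2)$ is clear. The group of a non-trivial torus knot contains a non-trivial central element and a non-trivial commutator. A quotient in which both survive is not simple, which proves $(2)\Rightarrow(3)$. If $K$ is not a torus knot, then $E(K)$ is irreducible and is neither Seifert fibered nor a Sol manifold. So $(3)\Rightarrow(1)$ follows from Theorem~\ref{manifolds}.

If $K$ is not a torus knot, then $G(K)$ has trivial center, and the corollary follows from the theorem. For the $(p,q)$--torus knot, with $2\le p<q$ after taking a mirror image if necessary, the quotient by the center is $(\Z/p\Z)*(\Z/q\Z)$. Corollary~\ref{Caprace} applies to this group. \qed

\subsection{Proof of Theorem~\ref{fillings}}

By Theorem~\ref{IMT}, it suffices to show that $\pi_1(K(1/m))$ has Property $(\Alt)$ for large $m$. If $K$ is hyperbolic, then so is $K(1/m)$ for large $m$, and Theorem~\ref{manifolds} applies.

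Suppose that $K$ is a satellite knot, and let $X$ be the JSJ piece of $E(K)$ containing $\partial E(K)$. If $X$ is hyperbolic, then so is its filling $X(1/m)$ for large $m$. If $X$ is Seifert fibered, then for large $m$ the fibration extends over $X(1/m)$, and the index of the new exceptional fiber tends to infinity with $m$. So for large $m$ the base orbifold is hyperbolic, while the fiber slopes on the remaining boundary tori are unchanged.

In both cases the JSJ tori of $E(K)$ cut $K(1/m)$ into irreducible pieces with incompressible boundary. Each piece is hyperbolic or is Seifert fibered over a hyperbolic orbifold, and the fibers of adjacent Seifert pieces do not match. Hence $K(1/m)$ is irreducible and has a non-trivial JSJ decomposition \cite[Section~1.6]{AFW}, so it is not Seifert fibered. Its fundamental group is infinite and perfect, so it is not a Sol manifold. Theorem~\ref{manifolds} applies again. \qed

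\end{document}
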